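# On the Coulomb phase in four-dimensional $\mathbb Z_N$ gauge theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every $N\ge5$, the $\mathbb Z_N$ lattice gauge theory on $\mathbb Z^4$ with the Villain action has an intermediate phase. In this phase both Wilson and 't Hooft loops obey a perimeter law, and some local observable has non-summable correlations. This was predicted in 1979, and was proved by Fröhlich and Spencer for sufficiently large $N$. We also prove that the $U(1)$ Villain theory is deconfined for all $\beta\ge0.795$.

The proof combines a Peierls bound for the monopole current with reflection positivity in coordinate and diagonal hyperplanes. It uses no cluster expansion.

## 1. Introduction

### Background and main results

Let $G_\infty=\mathbb R/2\pi\mathbb Z$, and for $2\le N<\infty$ let $G_N$ be its subgroup of order $N$. A *gauge field* assigns a value $\theta(e)=-\theta(-e)\in G_N$ to every oriented edge of $\mathbb Z^4$. We write $d\theta(p)$ for the sum of these values around a plaquette $p$. The *Villain model* on a box $\Lambda$ is the probability measure whose density with respect to Haar measure is proportional to
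$$
\prod_{p\subset\Lambda}w(d\theta(p)),\qquad w(s)=\sum_{n\in\mathbb Z}e^{-\frac\beta2(s+2\pi n)^2}=\frac1{\sqrt{2\pi\beta}}\sum_{n\in\mathbb Z}e^{-\frac{n^2}{2\beta}}e^{ins}. \tag{1.1}
$$
The boundary condition is *free* if no edge is constrained, and *wired* if $\theta=0$ on $\partial\Lambda$. The infinite volume limits are denoted by $\mu^{\rm f}_{N,\beta}$ and $\mu^{\rm w}_{N,\beta}$ (see Section 2.2).

Two observables distinguish the phases. Let $S$ be the indicator function of the plaquettes of an oriented $a\times b$ rectangle in a coordinate plane. Let $S^*$ be that of the plaquettes dual to such a rectangle of the dual lattice. The *Wilson loop* and, for finite $N$, the *'t Hooft loop* are
$$
W(a,b)=\mathbf E\prod_p e^{iS(p)d\theta(p)},\qquad H(a,b)=\mathbf E\prod_p\frac{w(d\theta(p)+2\pi S^*(p)/N)}{w(d\theta(p))}.
$$
Duality exchanges the two and replaces $\beta$ with
$$
\beta^*=\frac{N^2}{4\pi^2\beta}.
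$$
For small $\beta$, the Wilson loop decays exponentially in the area $ab$ [15]. This is the *confining* phase. By duality the 't Hooft loop does so for large $\beta$, in the *Higgs* phase.

Elitzur, Pearson and Shigemitsu [6], Horn, Weinstein and Yankielowicz [13], and Ukawa, Windey and Guth [18] argued that a massless *Coulomb phase* separates these two regimes unless $N$ is small. The predicted range is $N\ge5$; see [4] for early simulations and [19] for recent numerical work. Guth [12] proved that the $U(1)$ theory is deconfined for large $\beta$. Fröhlich and Spencer [10] gave a second proof, and showed that for sufficiently large $N$ there is an interval of $\beta$ in which both loops obey a perimeter law. To our knowledge, this has remained the best rigorous result on the range of $N$.

Our first result covers the whole predicted range. Set
$$
\beta_0=0.795 .
$$

**Theorem 1.1.** *Let $5\le N<\infty$ and $\beta_0\le\beta\le N^2/(4\pi^2\beta_0)$. The following hold under both $\mu^{\rm f}_{N,\beta}$ and $\mu^{\rm w}_{N,\beta}$.*

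*(i) There exists $C<\infty$ such that for all $a,b\ge1$,*
$$
W(a,b)\ge e^{-C(a+b)}\qquad\text{and}\qquad H(a,b)\ge e^{-C(a+b)}.
$$

*(ii) There exists a gauge invariant function $A$ of finitely many edges whose translates $U_xA$ satisfy*
$$
\sum_{x\in\mathbb Z^4}|\mathbf{Cov}(A,U_xA)|=\infty .
$$

Since $2\pi\beta_0<4.996$, the interval in the theorem contains a neighborhood of the self-dual point $N/2\pi$. In particular the model has at least three phases. For $N\le4$ the Villain model is expected to have only two, but we do not prove this.

Both parts rest on an analysis of the $U(1)$ theory.

**Theorem 1.2 (Deconfinement).** *Let $\beta\ge\beta_0$. Under $\mu^{\rm f}_{\infty,\beta}$ we have $W(a,b)\ge e^{-C(a+b)}$ for some $C<\infty$ and all $a,b\ge1$. Moreover, the two-point function of $(w'/w)(d\theta(p))$ is not summable.*

For comparison, simulations place the transition of the $U(1)$ Villain theory near $\beta=0.65$ [14].

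### Outline of the approach

The obstacle to deconfinement is the *monopole current* $m$, a divergence-free integer flow on the dual lattice. Banks, Myerson and Kogut [3] located the transition heuristically by comparing the energy and the entropy of a single monopole loop. The difficulty in making this rigorous is the long-range interaction between loops. In Section 3 we avoid it by applying Gaussian domination to a test function supported on a path. A weighted count of self-avoiding paths then shows that the clusters of $m$ have exponential tails for $\beta\ge\beta_0$. This is the only step where the value of $\beta_0$ matters.

Exponential tails give no independence between distant clusters, and our bound is far too weak to start an expansion. We use reflection positivity instead. In Section 4 we show that any local observable that is odd under two coordinate reflections has a bounded spectral density. This applies to the surfaces spanned by the monopole clusters.

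In Section 5 we surround two opposite charges by an electric field of bounded energy, in the spirit of Dirac [5] (see also [8]). Such a dressing is ambiguous in the presence of monopoles, and we resolve the ambiguity using only the past of the configuration. The dressed pair survives one time step with an amplitude bounded away from zero. Repeated reflections turn this into a lower bound for square loops. Theorem 1.1(i) then follows by the comparison and duality argument of [6, 10]. Non-summability is proved in Section 6.

## 2. The field strength and its Gaussian structure

We write $x=(x_0,x_1,x_2,x_3)$ and call $t=x_0$ time. A $k$-*form* is an odd function on oriented $k$-cells. The exterior derivative is $d$, and $\delta$ is its adjoint for the inner product $\langle\cdot,\cdot\rangle$ that counts each unoriented cell once. The map $\star$ identifies $k$-forms with $(4-k)$-forms on the dual lattice, and exchanges $d$ and $\delta$ up to sign.

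We write $|v|$ for the $\ell^2$ norm of a form and $\|A\|$ for the $L^2$ norm of a random variable. Test forms are real and finitely supported. Constants $c,C>0$ may depend on $N$ and $\beta$.

### 2.1. Gaussian sums over lattices

Let $\rho(x)=e^{-s|x|^2}$ on $\mathbb R^n$ with $s>0$, and write $\rho(X)=\sum_{x\in X}\rho(x)$. For a discrete subgroup $L$, put $f_L(x)=\rho(L+x)/\rho(L)$. The next lemma is due to Regev and Stephens-Davidowitz [16]. We include the short proof.

**Lemma 2.1.** *(a) If $M\subset L$, then $f_M\le f_L$.*

*(b) The covariance matrix of the law proportional to $\rho$ on $L+x$ dominates that of the law proportional to $\rho$ on $L$.*

*Proof.* For a coset $K\in L/2L$ let $h_K(z)=\sum_{u\in K}\rho((u+z)/\sqrt2)$. Passing to the sum and the difference of two lattice points gives
$$
\rho(L+x)\rho(L+y)=\sum_Kh_K(x+y)h_K(x-y).
$$
In particular $\sum_Kh_K(z)^2=\rho(L+z)\rho(L)$, so by Cauchy–Schwarz
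$$
f_L(x)^2f_L(y)^2\le f_L(x+y)f_L(x-y).
$$
Expanding the logarithm to second order in $y$ gives (b). The same inequality for $M$ implies $2f_M(x)f_M(y)\le f_M(x+y)+f_M(x-y)$. Summing over $y\in L/M$ gives (a). ∎

### 2.2. The infinite volume limit and duality

In the wired case we discard all cells contained in $\partial\Lambda$. By the Fourier series in (1.1), for every integer $2$-form $S$,
$$
\mathbf E\,e^{i\langle d\theta,S\rangle}=f_L(S),\qquad \rho(n)=e^{-|n|^2/2\beta}. \tag{2.1}
$$
Here $L$ is the group of integer $2$-forms $n$ on $\Lambda$ with $\delta n\equiv0$ mod $N$ on all retained edges. For $N=\infty$ the condition is $\delta n=0$.

Adding unconstrained integer coordinates does not change $f_L(S)$. Hence by Lemma 2.1(a), the expectation (2.1) increases with $\Lambda$ in the free case and decreases in the wired case. All other characters have mean zero in large boxes, by gauge invariance. The two limits therefore exist and are invariant under all lattice symmetries. The same lemma gives
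$$
W^{\rm w}_{N,\beta}\ge W^{\rm f}_{N,\beta}\ge W^{\rm f}_{\infty,\beta}>0. \tag{2.2}
$$

For finite $N$ we can instead use the first series in (1.1). The form $k=\frac N{2\pi}(d\theta+2\pi n)$ has weight $e^{-|k|^2/2\beta^*}$. It ranges, with constant multiplicity, over the group $L'$ of integer $2$-forms with $dk\equiv0$ mod $N$ on all retained cubes. Thus $H=f_{L'}(S^*)$ with this weight. The group $\star L'$ is the group $L$ of a dual box with the opposite boundary condition, so
$$
H^{\rm f}_{N,\beta}=W^{\rm w}_{N,\beta^*},\qquad H^{\rm w}_{N,\beta}=W^{\rm f}_{N,\beta^*}. \tag{2.3}
$$

### 2.3. The field strength

As in [11], we treat the summation variables in (1.1) as random. Given $\theta$, sample $F(p)\in d\theta(p)+2\pi\mathbb Z$ independently for all plaquettes, with probabilities proportional to $e^{-\beta F(p)^2/2}$. The *monopole current* is the closed integer $3$-form
$$
m=dF/2\pi .
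$$
Completing the square and using (1.1), we get in finite volume
$$
\mathbf E\,e^{\langle F,v\rangle}=e^{|v|^2/2\beta}\sum_{n\in L}\frac{\rho(n)}{\rho(L)}\cos\frac{\langle n,v\rangle}\beta . \tag{2.4}
$$
This yields the classical *Gaussian domination* (cf. [9]), in finite and infinite volume:
$$
\mathbf E\,e^{\langle F,v\rangle}\le e^{|v|^2/2\beta},\qquad \|\langle F,v\rangle\|^2\le|v|^2/\beta. \tag{2.5}
$$
For $N=\infty$ we may shift $\theta$ by any test $1$-form $\eta$. This leaves $m$ unchanged and gives
$$
\mathbf E[G(F)]=\mathbf E\big[G(F+d\eta)\,e^{-\beta\langle F,d\eta\rangle-\beta|d\eta|^2/2}\big]. \tag{2.6}
$$
In particular $\langle F,d\eta\rangle$ is then a centered Gaussian of variance $|d\eta|^2/\beta$, independent of $m$.

### 2.4. Reflection positivity

A function of $(\theta,F)$ *lives* in a region if it depends only on the cells contained in that region. For a reflection $r$, let $G^r=\overline{G\circ r}$. The following fact is standard [7, 15].

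**Lemma 2.2.** *Let $r$ be the reflection in a hyperplane $x_i=s$ or $x_i\pm x_j=s$, where $s\in\mathbb Z$. If $G$ lives in one of the two closed half-spaces, then $\mathbf E[GG^r]\ge0$. The same holds for $x_i=s\in\mathbb Z+\frac12$, in the gauge where $\theta=0$ on the edges crossing the hyperplane.*

*Proof.* Take a symmetric box and condition on the variables in the hyperplane. The density is the product of a function living on one side, its mirror image, and one factor $w(A-A\circ r)$ for every plaquette cut by the hyperplane. Here $A$ is the sum of $\theta$ over the edges of that plaquette on the first side. The Fourier coefficients of $w$ are positive, so $\mathbf E[GG^r]$ is an average of squared moduli. Now let the box grow. ∎

The choice of gauge does not affect functions of $F$ or Wilson loops. If $G$ and $G'$ live on opposite sides, the lemma gives
$$
|\mathbf E[GG']|^2\le\mathbf E[GG^r]\,\mathbf E[G'G'^{\,r}]. \tag{2.7}
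$$

## 3. Monopole clusters

In Sections 3 and 4 we take $2\le N\le\infty$, $\beta\ge\beta_0$, and either of the two infinite volume measures. The form $\star m$ is a divergence-free flow on the dual lattice. A *cluster* $K$ is a connected component of the set of edges where this flow is nonzero. Let $B_K$ be its bounding box and $\operatorname{diam}K$ the longest side of $B_K$.

**Proposition 3.1.** *The probability that a given dual vertex lies in a cluster of diameter at least $k$ is at most $2(0.999)^{k/2}$.*

### 3.1. A weighted count of paths

Let $\gamma$ be a self-avoiding path with oriented edges $\gamma_1,\dots,\gamma_n$. Step $j$ is a *turn* if $\gamma_j\perp\gamma_{j-1}$. A turn is a *U-turn* if $\gamma_j$ and $\gamma_{j-2}$ point in opposite directions. A *contact* of step $j$ is an earlier edge of $\gamma$ that faces $\gamma_j$ across a plaquette and points in the opposite direction.

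Let $k_j\le6$ be the number of contacts of step $j$. Put $s_j=k_j+1$ if step $j$ is a turn, and $s_j=k_j$ otherwise. With $\bar u=0.115$, define for $0\le s\le7$
$$
u_s=\min\{\bar u,(1-s\bar u)/6\}>0,\qquad g_s=2u_s-6u_s^2-2s\bar uu_s,\qquad q_s=e^{-15.69\,g_s}.
$$
Direct evaluation gives the following bounds.

| $s$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|---|
| $g_s\ge$ | .15065 | .1242 | .09775 | .0715 | .0486 | .0301 | .016 | .0063 |
| $q_s\le$ | .0941 | .1425 | .2158 | .3257 | .4665 | .6236 | .778 | .906 |

**Lemma 3.2.** *The sum of $\prod_jq_{s_j}$ over all self-avoiding paths of length $n$ from a given vertex is at most $2(0.999)^n$.*

*Proof.* Let $\epsilon(\gamma)=0$ if the last step is a turn but not a U-turn, and $\epsilon(\gamma)=1$ otherwise. Define
$$
h(\gamma)=1-\frac{k_n+\epsilon(\gamma)}{20}\in[0.65,1].
$$
It suffices to show that the self-avoiding extensions $\gamma'$ of $\gamma$ by one step satisfy
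$$
\sum_{\gamma'}q_{s_{n+1}}h(\gamma')\le0.999\,h(\gamma). \tag{3.1}
$$
Indeed, the sum in the lemma is then at most $8q_0\frac{0.95}{0.65}(0.999)^{n-1}$.

Let $x$ be the endpoint of $\gamma$. There are seven non-backtracking directions from $x$. Call one *blocked* if it leads to a visited vertex. We need two observations.

First, at least $k_n$ of the six directions perpendicular to $\gamma_n$ are blocked. Indeed, each contact of step $n$ starts at a neighbor of $x$ in a different such direction.

Second, a contact of a new edge $(x,x+f)$ has the form $(z+f,z)$, where $z$ is a visited neighbor of $x$. At most one edge of $\gamma$ enters $z$, so $z$ produces at most one contact over all choices of $f$. The predecessor of $x$ produces one only if the new step is a U-turn. This requires $\epsilon(\gamma)=0$, because two consecutive U-turns would close a square. Call the other contacts *extra*. Their total number, over all extensions, is at most the number of blocked directions.

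If the new step has $j$ extra contacts, its term in (3.1) is bounded as follows.

| new step | term | $j=0$ | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|---|---|
| straight | $q_j(0.95-j/20)$ | .0894 | .1283 | .1835 | .2606 | .3499 | .4366 | .5057 |
| other turn | $q_{j+1}(1-j/20)$ | .1425 | .2051 | .2932 | .3966 | .4989 | .5835 | – |
| U-turn | $q_{j+2}(0.9-j/20)$ | .1943 | .2769 | .3732 | .4677 | .5446 | .5889 | – |

Every entry is at most $b+0.091j$, where $b=0.091$, $0.1425$ and $0.195$ in the three rows respectively. Assign these values $b$ to all seven directions, using the value $0.195$ only when $\epsilon(\gamma)=0$. They add up to $0.9985$ if $\epsilon(\gamma)=0$, and to $0.946$ if $\epsilon(\gamma)=1$.

Each blocked direction removes its own value $b$ from this total and adds at most $0.091$ through an extra contact. The net change is never positive, and it is at most $-0.0515$ for a perpendicular direction. The left-hand side of (3.1) is therefore at most
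$$
0.9985-0.0515k_n\le0.999(1-0.05k_n)\qquad\text{if }\epsilon(\gamma)=0,
$$
$$
0.946-0.0515k_n\le0.999(0.95-0.05k_n)\qquad\text{if }\epsilon(\gamma)=1.
$$
This proves (3.1). ∎

*Proof of Proposition 3.1.* Put $\kappa=2\pi^2\beta\ge15.69$. By (2.5), every test $1$-form $u$ on the dual lattice satisfies
$$
\mathbf E\,e^{2\kappa\langle\star m,u\rangle}\le e^{\kappa|du|^2}.
$$
Call a self-avoiding dual path $\gamma$ *open* if $\star m(\gamma_j)\ge1$ for all $j$. Let $u$ be equal to $u_{s_j}$ on $\gamma_j$ and to zero off the path.

Each edge lies in six plaquettes. Two distinct edges of $\gamma$ give a positive cross term in $|du|^2$ only if they form a turn or a contact. Bounding the value on the earlier edge by $\bar u$, we obtain
$$
|du|^2\le\sum_j\big(6u_{s_j}^2+2s_j\bar uu_{s_j}\big).
$$
By Markov's inequality,
$$
\mathbf P(\gamma\text{ is open})\le\exp\Big(-2\kappa\sum_ju_{s_j}+\kappa|du|^2\Big)\le\prod_jq_{s_j}.
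$$

By Lemma 3.2, the set of vertices reachable from $x$ by open paths is almost surely finite. No current leaves this set, so by conservation none enters it. It is therefore the whole cluster of $x$. If its diameter is at least $k$, there is an open path from $x$ of length at least $k/2$. Lemma 3.2 now gives the claim. ∎

### 3.2. Filling the clusters

Let $B$ be a box of the dual lattice of $\mathbb Z^4$ or $\mathbb Z^3$. A form is *carried by* $B$ if it vanishes on all cells whose centers are outside $B$. Such forms are dual to chains in $B$, and $B$ is contractible. Hence every closed form $\alpha$ carried by $B$ (with total sum zero, if it has top degree) equals $d\xi$ for some $\xi$ carried by $B$.

Contracting $B$ one coordinate at a time gives such a $\xi$ that is integer whenever $\alpha$ is, and whose $\ell^1$ norm is at most $4\operatorname{diam}B$ times that of $\alpha$. We denote by $I_B\alpha$ the real solution carried by $B$ with the smallest $\ell^2$ norm. It depends linearly on $\alpha$, and its definition respects all lattice symmetries.

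Let $m_K$ be the restriction of $m$ to a cluster $K$. The *polarization* is the $2$-form
$$
P=\sum_{k\ge1}P^{(k)},\qquad P^{(k)}=\sum_{K:\ \operatorname{diam}K=k}I_{B_K}m_K .
$$
The sum is almost surely locally finite, and $F-2\pi P$ is closed.

The variable $P^{(k)}(p)$ depends only on $m$ within distance $k+2$ of $p$. It is bounded by $Ck$ times the $\ell^1$ norm of $m$ in that region, and it vanishes unless the region contains a cluster of diameter $k$. By (2.5), Proposition 3.1 and Cauchy–Schwarz,
$$
\|P^{(k)}(p)\|\le Ce^{-ck}. \tag{3.2}
$$

## 4. An infrared bound for antisymmetric observables

We say that $A$ is *odd in direction* $i$ if it changes sign under the reflection in $x_i=\frac12$. The next result is a lattice counterpart of the unitarity bound for antisymmetric tensor fields.

**Proposition 4.1.** *Let $A\in L^2$ be a function of $F$ that lives in $[-k,k]^4$ and is odd in two distinct directions. Then for every finitely supported $f$,*
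$$
\Big\|\sum_xf(x)U_xA\Big\|^2\le Ck^{14}\|A\|^2\sum_x|f(x)|^2 .
$$

For $G\in L^2$ define the measure $\nu_G$ on $(\mathbb R/2\pi\mathbb Z)^4$ by $\mathbf E[\bar G\,U_xG]=\int e^{ip\cdot x}d\nu_G(p)$. We first bound its one-dimensional marginals. Spectral representations in diagonal directions were used for the Ising model in [1].

**Lemma 4.2.** *Let $v=e_i$ or $v=e_i\pm e_j$. Let $G\in L^2$ be a local function of $F$ living in $\{|x\cdot v|\le k\}$, where $k\ge1$ is an integer. For every continuous $h\ge0$ on the circle,*
$$
\int h(p\cdot v)\,|\sin(p\cdot v)|\,d\nu_G(p)\le Ck\|G\|^2\int h(q)\,dq .
$$
*If $v=e_i$ and $G$ is odd in direction $i$, the factor $|\sin(p\cdot v)|$ can be omitted.*

*Proof.* Put $c(n)=\mathbf E[\bar G\,U_{nv}G]$. By Lemma 2.2, $\mathbf E[G_1^rG_2]$ is a positive semidefinite inner product on functions living in $\{x\cdot v\ge0\}$, and its norm is at most the $L^2$ norm. In the usual way [15], $U_v$ induces a self-adjoint contraction on the associated Hilbert space. By the spectral theorem,
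$$
c(2k+n)=\int_{-1}^1\lambda^n\,d\sigma(\lambda),\qquad n\ge0,
$$
for a complex measure $\sigma$ of total variation at most $\|G\|^2$.

For real $s$ we have $|1-se^{iq}|\ge|\sin q|$. Summing the geometric series, we get for $0<z<1$
$$
\Big|\sum_nz^{|n|}c(n)e^{-inq}\Big|\le\Big(4k+\frac2{|\sin q|}\Big)\|G\|^2 .
$$
Multiplying by $h(q)|\sin q|$, integrating, and letting $z\to1$ proves the first claim.

If $G$ is odd, Lemma 2.2 for the hyperplane $x_i=(n+1)/2$ gives $c(n)\le0$ for $n\ge2k$. On the other hand, $\sum_n(1-|n|/l)_+c(n)\ge0$ for every $l$. Hence
$$
\sum_{|n|\ge2k}|c(n)|\le\sum_{|n|<2k}|c(n)|\le4k\|G\|^2,
$$
which proves the second claim. ∎

*Proof of Proposition 4.1.* Say $A$ is odd in directions $0$ and $1$, and write $\nu=\nu_A$. We must show that $\nu\le Ck^{14}\|A\|^2\,dp$.

Lemma 4.2 applies to any linear combination of translates of $A$ in directions orthogonal to $v$. Forming such a combination multiplies $\nu$ by the squared modulus of a trigonometric polynomial. By approximation, we may multiply $\nu$ by any nonnegative continuous function of the corresponding variables. The lemma can therefore be applied in mutually orthogonal directions one after another.

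Let $\nu_\perp$ be the marginal of $\nu$ in $(p_2,p_3)$. The directions $e_0$ and $e_1$ give
$$
\nu\le Ck^2\,dp_0\,dp_1\otimes\nu_\perp . \tag{4.1}
$$
The four orthogonal directions $e_0\pm e_2$ and $e_1\pm e_3$ give
$$
\prod_\pm|\sin(p_0\pm p_2)\sin(p_1\pm p_3)|\cdot\nu\le Ck^4\|A\|^2\,dp . \tag{4.2}
$$

Let $D$ be the set where one of these four sines has modulus less than $\varepsilon$. For each $(p_2,p_3)$ the section of $D$ has Lebesgue measure at most $C\varepsilon$. Take $\varepsilon=c/k^2$ with $c$ small. By (4.1), the $(p_2,p_3)$-marginal of $\mathbf 1_D\nu$ is at most $\nu_\perp/2$. So $\nu_\perp$ is at most twice the marginal of $\mathbf 1_{D^c}\nu$, and (4.2) yields
$$
\nu_\perp\le Ck^4\varepsilon^{-4}\|A\|^2\,dp_2\,dp_3 .
$$
Inserting this in (4.1) finishes the proof. ∎

The value of $P^{(k)}$ on the plaquette spanned by $e_i$ and $e_j$ at the origin is odd in directions $i$ and $j$. Writing $P_k=\sum_{l\le k}P^{(l)}$ and using (3.2), we obtain the following.

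**Corollary 4.3.** *There are $C<\infty$ and $\varepsilon_k\to0$ such that for all $k$ and all test $2$-forms $v$,*
$$
\|\langle P_k,v\rangle\|\le C|v|,\qquad\|\langle P-P_k,v\rangle\|\le\varepsilon_k|v| .
$$

## 5. The perimeter law

In this section we work under $\mu^{\rm f}_{\infty,\beta}$ with $\beta\ge\beta_0$. Let $R$ be a power of two and $y^\pm=\pm Re_1\in\mathbb Z^3$. Let
$$
\mathcal L_T=\exp\big(i\theta([0,T]\times y^-)-i\theta([0,T]\times y^+)\big)
$$
be a pair of opposite Wilson lines in the time direction. The main step is a bound for $T=1$ that is uniform in $R$.

**Proposition 5.1.** *There is $c>0$ such that the following holds for all large $R$. There are functions $\psi^-$ and $\psi^+$ of modulus at most $1$, living in $\{t\le0,\ |x_1|\le4R\}$ and $\{t\ge1,\ |x_1|\le4R\}$ respectively, such that*
$$
|\mathbf E[\psi^-\mathcal L_1\psi^+]|\ge c .
$$

### 5.1. Pairing the monopoles from one side

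For a form $\alpha$ on $\mathbb Z^4$, let $\alpha_t$ be its restriction to time $t$, and let $\alpha'(\sigma)=\alpha([0,1]\times\sigma)$. These are forms on $\mathbb Z^3$, and $(d\alpha)'=\alpha_1-\alpha_0-d\alpha'$. In particular, for every cluster $K$,
$$
F_1-F_0=dF'+2\pi m',\qquad m_{K,1}-m_{K,0}=dm_K'. \tag{5.1}
$$

A *past cluster* $J$ is a component of the part of the current carried by the cubes contained in $\{t\le0\}$. By conservation, its time-zero charges $m_{J,0}$ sum to zero. We use the fillings of Section 3.2 in the spatial projection of the bounding box of $J$, and drop the box from the notation. Choose an integer $2$-form $\xi_J$ with $d\xi_J=m_{J,0}$, and set
$$
\bar\xi_J=Im_{J,0},\qquad\lambda_J=I(\xi_J-\bar\xi_J).
$$
We need both fillings: $\xi_J$ is integer, while $\bar\xi_J$ respects the symmetries. *Future clusters*, in $\{t\ge1\}$, are treated in the same way with $m_{J,1}$.

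For a cluster $K$, let $\xi^-_K,\bar\xi^-_K,\lambda^-_K$ be the sums of these forms over the past clusters contained in $K$. Let $\xi^+_K,\bar\xi^+_K,\lambda^+_K$ be the sums over the future ones. By (5.1), the forms $m_K'-\xi_K^++\xi_K^-$ and $m_K'-\bar\xi_K^++\bar\xi_K^-$ are closed. In the projection of $B_K$, choose an integer $1$-form $\zeta_K$ and define $Q_K$ by
$$
d\zeta_K=m_K'-\xi_K^++\xi_K^-,\qquad Q_K=I(m_K'-\bar\xi_K^++\bar\xi_K^-).
$$
Then $\zeta_K+\lambda_K^+-\lambda_K^--Q_K$ is closed, so it equals $d\varphi_K$ for a function $\varphi_K$ carried by the same box.

All choices are made by fixed rules that commute with spatial translations. Dropping the index $K$ means summing over all clusters, and these sums are almost surely locally finite. We obtain
$$
(F_1-2\pi\xi^+)-(F_0-2\pi\xi^-)=d(F'+2\pi\zeta),\qquad\zeta+\lambda^+-\lambda^-=Q+d\varphi. \tag{5.2}
$$
The fields $\xi^-,\lambda^-$ live in $\{t\le0\}$, and $\xi^+,\lambda^+$ live in $\{t\ge1\}$.

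**Lemma 5.2.** *For every test $1$-form $\Phi$ on $\mathbb Z^3$, we have $\|\langle F'+2\pi Q,\Phi\rangle\|\le C|\Phi|$.*

*Proof.* The term $F'$ is covered by (2.5). Let $Q^{(k)}$ be the contribution to $Q$ of the clusters of diameter $k$, evaluated on the edge $(0,e_i)$. It lives within distance $k+3$ of the origin, and $\|Q^{(k)}\|\le Ce^{-ck}$ as in (3.2).

The reflection in $x_i=\frac12$ reverses the edge. The reflection in $t=\frac12$ changes the sign of $m'$ and exchanges $\bar\xi^+$ with $\bar\xi^-$. Hence $Q^{(k)}$ is odd in directions $0$ and $i$. Apply Proposition 4.1 and sum over $k$. ∎

### 5.2. Dressed charges

*Proof of Proposition 5.1.* We proceed in four steps.

**Step 1: a flow of bounded energy.** Let $\alpha_j$ be the uniform probability measure on $\{0,\dots,2^j-1\}^3$. Moving mass in one coordinate direction at a time gives a $1$-form $\Phi_j$ with $\delta\Phi_j=\alpha_{j+1}-\alpha_j$. It is supported in $[0,2^{j+1}]^3$ and bounded pointwise by $4^{-j}$, so $|\Phi_j|^2\le C2^{-j}$.

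Write $R=2^l$. Let $\tilde\Phi$ move the translate of $\alpha_l$ at $y^-$ to its translate at $y^+$ along the direction $e_1$. Then $|\tilde\Phi|^2\le C/R$. Put
$$
\Phi=\sum_{j<l}\big(\Phi_j(\cdot-y^-)-\Phi_j(\cdot-y^+)\big)+\tilde\Phi .
$$
Let $\ell$ be the indicator of the straight path from $y^-$ to $y^+$. Then $\delta\Phi=\delta\ell=\mathbf 1_{y^+}-\mathbf 1_{y^-}$. Hence $\Phi-\ell=\delta\omega$ for a real $2$-form $\omega$. All these forms can be taken with support in $[-2R,2R]^3$.

Define
$$
\Gamma^-=\langle F_0-2\pi\xi^-,\omega\rangle+2\pi\langle\lambda^-,\Phi\rangle,\qquad
\Gamma^+=\langle F_1-2\pi\xi^+,\omega\rangle+2\pi\langle\lambda^+,\Phi\rangle,
$$
and
$$
\Psi=e^{i(\Gamma^+-\Gamma^-+\langle F',\ell\rangle)}=e^{-i(\Gamma^-+\langle\theta_0,\ell\rangle)}\;\mathcal L_1\;e^{i(\Gamma^++\langle\theta_1,\ell\rangle)}. \tag{5.3}
$$
The second equality uses $F\equiv d\theta$ mod $2\pi$. By (5.2) and the integrality of $\langle\zeta,\ell\rangle$, we also have
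$$
\Psi=\exp i\Big(\langle F'+2\pi Q,\Phi\rangle+2\pi\varphi(y^+)-2\pi\varphi(y^-)\Big). \tag{5.4}
$$

**Step 2: the far field is small.** For $j_0\le l$ let
$$
Z=\Big\langle F'+2\pi Q,\sum_{j<j_0}\Phi_j\Big\rangle-2\pi\varphi(0).
$$
The phase in (5.4) equals $U_{y^-}Z-U_{y^+}Z+X$, where $\|X\|\le C2^{-j_0/2}$ by Lemma 5.2. Fix $j_0$ so that $\|X\|\le\frac18$ for all $l\ge j_0$. The variable $Z$ does not depend on $R$.

**Step 3: cancelling the near field.** The variables $e^{\langle F,v\rangle}$, with $v$ a test form, span a dense subspace of $L^2(F)$. This follows from (2.5) and the uniqueness of Laplace transforms. Choose a finite linear combination $Y$ of them with $\|Y-e^{-iZ}\|\le\frac18$. Then
$$
\big|\mathbf E[\Psi\cdot U_{y^-}Y\cdot U_{y^+}\bar Y]-1\big|\le\tfrac18+\tfrac18+\tfrac18\cdot\tfrac98<\tfrac12 .
$$
Expanding $Y$, we find a test form $v$ with $|\mathbf E[\Psi e^{\langle F,v\rangle}]|\ge c$. It is supported within distance $C$ of the two points $(0,y^\pm)$ and satisfies $|v|\le C$. These constants do not depend on $R$.

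Next we remove the part of $v$ that couples the past to the future. Let $\eta$ equal $v'/\beta$ on the spatial edges at time $1$, and zero elsewhere. The form $\tilde v=v-\beta d\eta$ has $\tilde v'=0$. Hence $\tilde v=v^-+v^+$, with $v^-$ supported in $\{t\le0\}$ and $v^+$ in $\{t\ge1\}$.

The phase of $\Psi$ is a linear function of $F$ plus a function of $m$. The shift $F\mapsto F+d\eta$ therefore multiplies $\Psi$ by a deterministic number of modulus one. By (2.6), with a new constant $c>0$,
$$
\big|\mathbf E\big[\Psi\,e^{\langle F,v^-\rangle}e^{\langle F,v^+\rangle}\big]\big|\ge c. \tag{5.5}
$$

**Step 4: truncation.** Replace $e^{\langle F,v^\pm\rangle}$ with $\min\{e^{\langle F,v^\pm\rangle},M\}$. By (2.5), a constant $M$ independent of $R$ makes the resulting error in (5.5) less than $c/4$.

Then omit from $\Gamma^\pm$ all past and future clusters of diameter greater than $R$. Only clusters that reach time $0$ or $1$, and whose projected box meets $[-2R,2R]^3$, contribute to $\Gamma^\pm$. By Proposition 3.1, the omission changes $\Gamma^\pm$ with probability tending to zero as $R\to\infty$. So this error is also less than $c/4$ for large $R$.

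The truncated functions live in $\{|x_1|\le4R\}$. Using the factorization (5.3) and dividing by $M^2$, we obtain $\psi^-$ and $\psi^+$. ∎

### 5.3. From parallel lines to rectangles

*Proof of the perimeter law in Theorem 1.2.* Suppose that $|\mathbf E[\psi^-\mathcal L_T\psi^+]|\ge c^T$, where $\psi^+$ lives in $\{t\ge T\}$ and $|\psi^+|\le1$. Apply (2.7) in the hyperplane $t=T$ with $G=\psi^-\mathcal L_T$. This gives
$$
\mathbf E[\psi^-\mathcal L_{2T}(\psi^-)^r]\ge c^{2T}.
$$
Starting from Proposition 5.1, we iterate up to $T=16R$ and then shift time by $-8R$. The result is a product of four factors of modulus at most $1$, whose expectation is at least $c^{16R}$. Two factors are Wilson lines along $x_1=\pm R$, $|t|\le8R$, in the $(t,x_1)$-plane. The other two live in $\{t\le-8R,\ |x_1|\le4R\}$ and $\{t\ge8R,\ |x_1|\le4R\}$.

We now use two diagonal reflections, each time bounding the second factor on the right of (2.7) by $1$.

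First reflect in $t=x_1$, keeping the side $t\le x_1$. The line $x_1=R$ now turns at $(t,x_1)=(R,R)$ and continues along $t=R$ to $(R,-8R)$. All other factors of the new product live in $\{t+x_1<0\}$.

Next reflect in $t=-x_1$, keeping the side $t+x_1\ge0$. The only factor on this side is the Wilson line from $(-R,R)$ through $(R,R)$ to $(R,-R)$, with one of its two orientations. Together with its mirror image it forms a square loop. Therefore
$$
W(2R,2R)\ge c^{64R} \tag{5.6}
$$
for all large powers of two $R$.

Finally we use the concavity argument of [2, 17]. Applying (2.7) to an integer or half-integer hyperplane gives $W(a,b)^2\le W(a,b-1)W(a,b+1)$, where $W(a,0)=1$. So $f=-\log W$ is nonnegative and concave in each variable. It follows that $f$ is nondecreasing in each variable and that $f(a,b)/b$ is nonincreasing in $b$.

Given $a\le b$, take the smallest $R$ for which (5.6) applies and $2R\ge a$. Put $b'=\max\{b,2R\}$. Then
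$$
f(a,b)\le f(2R,b')\le\frac{b'}{2R}f(2R,2R)\le Cb .\qquad∎
$$

*Proof of part (i) of Theorem 1.1.* The assumption says that $\beta\ge\beta_0$ and $\beta^*\ge\beta_0$. Combine the bound just proved with (2.2) and (2.3). ∎

## 6. Non-summability of correlations

For $n=(n_0,n_1,n_2,n_3)$, let $v_n$ be the $2$-form with $|v_n|=1$ that is a positive constant on the plaquettes of type $(0,1)$ based in $\prod_i[0,n_i)$, and zero elsewhere. We write $n\to\infty$ for $\min_in_i\to\infty$. If a stationary centered $2$-form $A$ has a summable two-point function in its $(0,1)$ component, then $\|\langle A,v_n\rangle\|^2$ converges as $n\to\infty$. We will show that such convergence can fail by comparing two shapes of boxes.

The space of $\ell^2$ $2$-forms is the orthogonal sum of the closures of the ranges of $d$ and $\delta$. Let $\Pi$ be the projection on the first summand. Then $|\Pi v_n|^2$ is the average of
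$$
\frac{\sin^2(p_0/2)+\sin^2(p_1/2)}{\sum_i\sin^2(p_i/2)}
$$
under a product of Fejér kernels. Under this law each $n_ip_i$ has a non-atomic limit. Therefore, as $l\to\infty$,
$$
|\Pi v_n|\to0\ \text{ for }n=(l^2,l^2,l,l),\qquad|v_n-\Pi v_n|\to0\ \text{ for }n=(l,l,l^2,l^2).
$$

Since $F-2\pi P$ is closed, (2.5) and Corollary 4.3 give
$$
\|\langle F-2\pi P,v_n\rangle\|\to0\qquad\text{along }n=(l^2,l^2,l,l). \tag{6.1}
$$
For $N=\infty$, the same bounds and the remark after (2.6) give, for every $k$,
$$
\beta\|\langle F,v_n\rangle\|^2\to1,\qquad\mathbf E[\langle F,v_n\rangle\langle P_k,v_n\rangle]\to0\qquad\text{along }n=(l,l,l^2,l^2). \tag{6.2}
$$

The next lemma says that the monopoles do not screen the field completely.

**Lemma 6.1.** *Let $\beta\ge\beta_0$. Under $\mu^{\rm f}_{\infty,\beta}$, the quantity $a(n)=\|\langle F,v_n\rangle\|^2$ does not converge to $1/\beta$ as $n\to\infty$.*

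*Proof.* Suppose that it does. Fix $k$ and put $b(n)=\mathbf E[\langle F,v_n\rangle\langle P_k,v_n\rangle]$. We first show that $b(n)$ converges.

Let $A=F\pm\varepsilon P_k$ with $0<\varepsilon\le1$. Fix a direction $i$ and the three sides $n_j$, $j\ne i$. Then
$$
\|\langle A,v_n\rangle\|^2=\sum_s(1-|s|/n_i)_+\,c(s),
$$
where $c(s)$ is the covariance of the normalized sums over two layers at distance $s$. We have $|c(s)|\le C$ by (2.5) and Corollary 4.3.

Put $\sigma_i=-1$ for $i=0,1$ and $\sigma_i=1$ for $i=2,3$. Lemma 2.2 gives $\sigma_ic(s)\ge0$ for $|s|\ge2k+8$. So if $n'$ is obtained from $n$ by increasing $n_i$, then
$$
\sigma_i\big(\|\langle A,v_{n'}\rangle\|^2-\|\langle A,v_n\rangle\|^2\big)\ge-Ck^2/n_i .
$$
Expanding the squares and using both choices of sign in $A$, we get
$$
2\varepsilon\,|b(n')-b(n)|\le|a(n')-a(n)|+C\varepsilon^2+Ck^2/n_i .
$$
Any two boxes are joined through their coordinatewise maximum by at most eight such moves. Since $\varepsilon$ is arbitrary, $b(n)$ is Cauchy as $n\to\infty$. By (6.2) its limit is zero.

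Along the sequence in (6.1), we have $a(n)-2\pi\mathbf E[\langle F,v_n\rangle\langle P,v_n\rangle]\to0$. Replacing $P$ with $P_k$ and using Corollary 4.3, we conclude that $1/\beta\le2\pi\varepsilon_k/\sqrt\beta$. This is false for large $k$. ∎

*End of the proof of Theorem 1.2.* If $F(p)$ had a summable two-point function, then $a(n)$ would converge. Its limit would be $1/\beta$ by (6.2), contrary to Lemma 6.1. The variables $F(p)$ are independent given $\theta$, with conditional means $-\beta^{-1}(w'/w)(d\theta(p))$. These means therefore have the same covariances as $F$ at distinct plaquettes. ∎

*Proof of part (ii) of Theorem 1.1.* Let $A_k=F-2\pi P_k$. This field is local, and it is centered by the symmetry $F\mapsto-F$. Write $\mathbf E^*$ for the expectation under $\mu^{\rm f}_{\infty,\beta^*}$ on the dual lattice. We claim that for every test form $v$,
$$
\beta\,\|\langle A_k,v\rangle\|^2\ge|v|^2-\beta^*\,\mathbf E^*\langle F,\star v\rangle^2 . \tag{6.3}
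$$

Let $\Lambda'$ be a dual box containing the support of $\star v$. Let $M$ be the group of closed integer $2$-forms whose duals are supported in $\Lambda'$. Consider the $\mathbb Z_N$ model on a much larger box $\Lambda$. By Section 2.2, $NF/2\pi$ has weight $e^{-|\cdot|^2/2\beta^*}$ on a group $L'\supset M$.

Condition on the coset of $NF/2\pi$ modulo $M$. This fixes $m$, and hence $\langle P_k,v\rangle$. By Lemma 2.1(b), the conditional variance of $\langle A_k,v\rangle$ is at least $(2\pi/N)^2$ times the variance of $\langle\cdot,v\rangle$ under the same weight on $M$.

Now $\star M$ is the group $L$ of the free $U(1)$ model on $\Lambda'$ at $\beta^*$. Expanding (2.4) to second order shows that the last variance equals
$$
\beta^*|v|^2-(\beta^*)^2\,\mathbf E^*_{\Lambda'}\langle F,\star v\rangle^2 .
$$
Also $(2\pi/N)^2\beta^*=1/\beta$. Let $\Lambda$ and then $\Lambda'$ grow; the second moments converge by (2.5). This proves (6.3).

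Suppose that $A_k(p)$ has a summable two-point function for every $k$. Then $\|\langle A_k,v_n\rangle\|$ converges as $n\to\infty$. By (6.1) and Corollary 4.3, its limit is at most $2\pi\varepsilon_k$. The right-hand side of (6.3) is nonnegative and does not depend on $k$. Hence
$$
\beta^*\,\mathbf E^*\langle F,\star v_n\rangle^2\to1\qquad\text{as }n\to\infty .
$$
Up to a lattice symmetry and a permutation of the sides, $\star v_n$ is again a form of the type $v_n$. Since $\beta^*\ge\beta_0$, this contradicts Lemma 6.1.

So some $A_k(p)$ has a non-summable two-point function. The observable $A=\mathbf E[A_k(p)\mid\theta]$ is local and gauge invariant, and it has the same two-point function outside a finite set. ∎
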